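\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{latexsym}
\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{The Wess-Zumino term for an embedded minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that any measurable union of Hopf circles in $S^3$ can be approximated in measure by regions bounded by closed embedded minimal surfaces. In particular the Wess-Zumino terms of such surfaces, once thought to equal $\pi$, are dense in $\R/2\pi\Z$. The surfaces are built from convex polyhedra with integer edge lengths, and the limiting Wess-Zumino term is given by the curvature of the polyhedron at its vertices.
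\end{abstract}

\section{Introduction}

A closed embedded surface $\Sigma=\partial\Omega$ in $S^3=SU(2)$ has Wess-Zumino term
$$\Gamma(\Sigma)=2\pi\,\frac{\vol(\Omega)}{\vol(S^3)}.$$
Hitchin \cite{Hit} expressed this invariant, for any harmonic map, through the energy and the holonomy of the Chern-Simons line bundle. Behind his work lay the old conjecture that an embedded minimal surface bisects the volume of $S^3$, so that $\Gamma=\pi$. This holds in genus zero and one, where the equator and the Clifford torus are the only examples \cite{Alm,Bre}, but Karcher, Pinkall and Sterling \cite{KPS} showed that it fails in general. One is left asking what restriction minimality does place on the enclosed volume, or indeed on the enclosed region.

The examples in the literature suggest little. Doublings and stackings \cite{KY,Kap2,Wiy} give sequences along which $\Gamma$ tends to $0$ or $\pi$, and we know of no other accumulation point that has been identified. Hitchin's nonconformal harmonic tori have a continuous range of $\Gamma$, but they are not minimal. His formula has recently been developed for surfaces of constant mean curvature in \cite{HHT}.

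We shall prove that no interval of values is excluded, and that the shape of the region can be prescribed to a large extent. Let $h:S^3\to S^2$ be the Hopf map. {\it For every measurable set $E\subset S^2$ there are closed connected embedded minimal surfaces $\Sigma_j=\partial\Omega_j$ in the round sphere $S^3$ such that the symmetric difference of $\Omega_j$ and $h^{-1}(E)$ has volume tending to zero.} Hence the Wess-Zumino terms of embedded minimal surfaces are dense in the circle. The full statement, Theorem \ref{main}, also prescribes the limiting distribution of the area of $\Sigma_j$, independently of $E$.

The source of the surfaces is a convex polyhedron $P\subset\R^3$ whose faces are triangles with integer sides and even perimeter. The Gauss image of $P$ is a net of geodesic arcs on $S^2$, one for each edge. Over the arc of an edge of length $\ell$ we lay $\ell$ nearly parallel sheets, each close to a Clifford torus. Over each vertex of the net we join the sheets by Karcher's saddle tower for the corresponding face. In Theorem \ref{poly} we perturb the result to an embedded minimal surface $\Sigma_m$, where $m$ is the number of periods in each tower. Colour the vertices of $P$ black and white so that the colour changes exactly along the edges of odd length. Then
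$$\lim_{m\to\infty}\Gamma(\Sigma_m)=\frac12\sum_{x\ {\rm black}}K(x),$$
where $K(x)$ is the angle defect at the vertex $x$. The position of the surface is governed by the sizes of the edge lengths, and the enclosed region by their parities. For a large polyhedron the parities can be chosen freely, and this gives the main theorem.

Gluing with Scherk surfaces goes back to Traizet \cite{Tra} and Kapouleas (see \cite{Kap1}). Choe and Soret \cite{CS} and Kapouleas and Wiygul \cite{KW} desingularized symmetric unions of Clifford tori, and Ketover \cite{Ket} has studied limits of minimal surfaces in lens spaces of large order. The general theorem announced in \cite{Kap1} concerns transverse double curves. Our limits are of another kind, since they have triple junctions and faces of high multiplicity, and are not unions of closed minimal surfaces. The closest construction is that of Chen and Traizet \cite{CT}, who glue saddle towers along balanced graphs in a flat torus by means of the Weierstrass representation. They need a rigidity hypothesis on the graph, and here the corresponding property is supplied by Dehn's theorem on convex polyhedra. We solve the equations modulo a substitute kernel, as Kapouleas does, and remove the obstruction by a variational argument.

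\section{Polyhedra and geodesic nets}

By a {\it polyhedron} we mean a compact convex polyhedron $P\subset\R^3$, with interior points, all of whose two-dimensional faces are triangles. Let $\cF$ be the set of faces and $n_f$ the outward unit normal of $f\in\cF$. An edge $e$ of length $\ell_e$, common to $f$ and $f'$, determines the shortest arc $\gamma_e$ from $n_f$ to $n_{f'}$ on the unit sphere. Its length $\theta_e\in(0,\pi)$ is the exterior dihedral angle. These arcs cut $S^2$ into convex cells $C_x$, one for each vertex $x$ of $P$. The cell $C_x$ consists of the outward normals of the supporting planes at $x$, and its area is the angle defect $K(x)$.

Call $P$ {\it admissible} if each $\ell_e$ is an integer and each face has even perimeter. Since $\partial P$ is simply connected, the vertices can then be coloured black and white, uniquely up to interchange, so that the ends of $e$ have different colours exactly when $\ell_e$ is odd.

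For $p=(p_f)\in (S^2)^{\cF}$ near $p^0=(n_f)$, let $\gamma_e(p)$ be the shortest arc from $p_f$ to $p_{f'}$, let $\theta_e(p)$ be its length, and let $v_{f,e}(p)$ be its unit tangent at $p_f$. The weighted length of the net and its gradient are
\begin{equation}
\Lambda(p)=\sum_e\ell_e\,\theta_e(p),\qquad \nabla_{p_f}\Lambda=-\sum_{e\subset f}\ell_e\,v_{f,e}(p).
\label{length}
\end{equation}
Note that $v_{f,e}(p^0)$ is the outward normal to the side $e$ in the plane of $f$.

We use Dehn's theorem \cite{Dehn}: {\it velocities of the vertices of a polyhedron which preserve all edge lengths to first order are those of a rigid motion}. The passage from $P$ to the net is the classical reciprocal figure of Maxwell.

\begin{prp}\label{net}
The point $p^0$ is critical for $\Lambda$, and the kernel of the Hessian there consists of the infinitesimal rotations of $S^2$.
\end{prp}
\begin{prf}
Put
$$E_{f,e}(p)=\ell_e\,p_f\times v_{f,e}(p)=\ell_e\,\frac{p_f\times p_{f'}}{|p_f\times p_{f'}|}.$$
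This vector has length $\ell_e$ and changes sign when $f$ and $f'$ are exchanged. At $p^0$ it is the edge $e$ itself, oriented as part of $\partial f$. By (\ref{length}), $\sum_{e\subset f}E_{f,e}=-p_f\times\nabla_{p_f}\Lambda$. The sides of a triangle sum to zero, so $p^0$ is critical.

If $\dot p$ lies in the kernel of the Hessian, then $\sum_{e\subset f}\dot E_{f,e}=0$ for each $f$. So $\dot E$ is a closed $1$-cochain on $\partial P$, and is therefore the coboundary of a set of velocities of the vertices. These preserve the edge lengths, since $\langle E,\dot E\rangle=0$. By Dehn's theorem $\dot E=\omega\times E$ for a fixed $\omega\in\R^3$. The unit vector $p_f$ is orthogonal to the three vectors $E_{f,e}$, which span a plane, so $\dot p_f=\omega\times p_f$. The converse follows from the invariance of $\Lambda$.
\end{prf}

\begin{prp}\label{round}
Let $P$ be a polyhedron whose vertices are coloured black and white in any way. For large $N$ there are admissible polyhedra $P_N$, with the same combinatorics and this colouring, such that the vertices of $P_N/N$ converge to those of $P$.
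\end{prp}
\begin{prf}
If $P$ has $V$ vertices then it has $3V-6$ edges. By Dehn's theorem the map $\R^{3V}\to\R^{3V-6}$ from vertices to edge lengths has a derivative with $6$-dimensional kernel, so it is a submersion at $P$. Small movements of the vertices preserve convexity and the combinatorics, because the faces are triangles. Choose integers $\ell_e^N$ within $1$ of $N\ell_e$, odd exactly when the ends of $e$ differ in colour. For large $N$ the numbers $\ell_e^N/N$ are the edge lengths of a polyhedron $P_N/N$ close to $P$. The colour changes an even number of times around each face, so the perimeters of $P_N$ are even.
\end{prf}

\section{Saddle towers}

Let $f\subset\R^2$ be a triangle with integer sides and perimeter $2k$. Write $\T=\R/2\pi\Z$, with coordinate $z$. The following surface is Karcher's saddle tower \cite{Kar} for $f$, regarded as a polygon with $2k$ sides of unit length. Convex polygons with straight angles, such as this one, are treated by P\'erez and Traizet \cite{PT}.

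\begin{prp}\label{tower}
There is a properly embedded minimal surface $\cT_f\subset\R^2\times\T$ with the following properties.
\begin{itemize}
\item It is conformally a sphere with $2k$ punctures, across which the Gauss map $\nu=(\nu_1,\nu_2,\nu_3)$ extends. The reflection $z\mapsto -z$ preserves it and exchanges two discs in the sphere, and $\nu_3$ has no zero in the interior of either disc.
\item It has $\ell_e$ ends, or wings, for each side $e$ of $f$. In Cartesian coordinates $(t,y)$ with the $t$-axis along the outward normal to $e$, these are graphs
$$y=y_i+\eta_i(t,z),\qquad t\ge R,\quad 1\le i\le\ell_e,$$
where $\eta_i$ and all its derivatives are $O(e^{-t})$ and $y_1<\dots<y_{\ell_e}$.
\end{itemize}
\end{prp}
\begin{prf}
Mark $2k$ points at unit spacing around $\partial f$, including the corners, and number them consecutively. Two marked points of opposite parity are more than $1$ apart unless they are consecutive. This is clear if they lie on one side. Otherwise they are at distances $i,j>0$ from a common corner, with $i-j$ odd, and so are more than $|i-j|$ apart.

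Label the unit segments alternately $+\infty$ and $-\infty$. Jenkins and Serrin \cite{JS} show that there is a minimal graph over $f$ with these boundary values under the following condition. For every simple polygon $Q\ne f$ with marked vertices, the segments in $\partial Q$ of each label must have total length less than half the perimeter of $Q$. Now around $\partial Q$ the parity changes from even to odd as often as from odd to even. The segments with a given label are changes of one kind, and every change of the other kind takes length at least $1$. So they make up at most half the perimeter. Equality would force all the remaining sides to be unit segments of $\partial f$, that is $Q=f$. The graph therefore exists.

By \cite{Kar,PT} its conjugate is a graph lying between two horizontal planes at unit distance, and meets them orthogonally. Reflection extends it to a properly embedded periodic surface whose quotient has genus zero. This has one Scherk-type end for each unit segment, running in the direction of the oriented segment. Rotating through a right angle and scaling by $\pi$ gives $\cT_f$.

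It remains to see that the $y_i$ are distinct. Two wings belonging to the same side are disjoint, so the difference of their graph functions has a sign. It is a bounded solution of a uniformly elliptic equation in divergence form on a half-cylinder. Since the cylinder is parabolic, its absolute value is bounded below by its minimum on the boundary circle, and cannot tend to zero.
\end{prf}

We also need to know that the tower is nondegenerate. The use of a conjugate Jacobi field for this purpose is an idea of Cos\'{\i}n and Ros \cite{CR}.

\begin{prp}\label{kernel}
Every bounded Jacobi field on $\cT_f$ is a linear combination of $\nu_1,\nu_2,\nu_3$.
\end{prp}
\begin{prf}
The Jacobi equation $\Delta u+|d\nu|^2u=0$ is conformally invariant, so a bounded solution extends smoothly across the punctures. We may suppose that $u$ is odd or even under the reflection. Let $D$ be one of the two closed discs. The solution $\nu_3$ vanishes on $\partial D$ and has one sign inside, so it is the first Dirichlet eigenfunction. Hence any solution vanishing on $\partial D$ is a multiple of $\nu_3$. This deals with odd $u$.

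Let $u$ be even. The $\R^3$-valued form $u\,{*d\nu}-\nu\,{*du}$ is closed on $D$, so it equals $dU$ for a smooth map $U:D\to\R^3$. The functions $u,\nu_1,\nu_2$ have zero normal derivative on $\partial D$, so $U_1,U_2$ are constant there and we may take them to be zero. Then $u^*=\langle U,\nu\rangle$ vanishes on $\partial D$. Moreover $\langle dU,d\nu\rangle=0$, and $d{*dU}=-2\,du\wedge d\nu$ is orthogonal to $\nu$. Hence $\Delta u^*=\langle U,\Delta\nu\rangle=-|d\nu|^2u^*$. So $u^*$ is a multiple of $\nu_3$, and after adding a constant to $U_3$ we have $\langle U,\nu\rangle=0$.

Differentiating this gives $\langle U,d\nu\rangle=*du$. Away from its branch points, use $\nu$ to identify $D$ locally with the unit sphere, and let $J$ be the complex structure. The last equation says that $U=J\nabla u$. The tangential part of $dU=u\,{*d\nu}-\nu\,{*du}$ then reads $J\nabla_X\nabla u=-uJX$. Thus $\nabla^2u$ is $-u$ times the metric, and $u$ is locally a linear function of $\nu$. By unique continuation it is so globally.
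\end{prf}

\section{Surfaces in a lens space}

Fix an admissible polyhedron $P$, take a large integer $m$ and put $\eps=1/m$. Let $M$ be the quotient of $S^3\subset\C^2$ by the group $\Z_m$ of $m$th roots of unity, with $m^2$ times the round metric. The Hopf map descends to $M$. Its fibres have length $2\pi$, and it is a Riemannian submersion onto a sphere of radius $m/2$.

We shall construct a surface in $M$ for each $p$ within a small distance $\delta$ of $p^0$ and each set of {\it phases} $\tau=(\tau_f)\in\T^{\cF}$. Constants are independent of $m,\delta,p$ and $\tau$.

\subsection{The approximate solution}

Choose $q_f\in h^{-1}(n_f)\subset S^3$, and identify the plane of $f$, which is $T_{n_f}S^2$, with the horizontal space at $q_f$ by the horizontal lift, scaled to be an isometry. Choose $A_f\in SU(2)$, depending smoothly on $p_f$, which carries the fibre over $n_f$ to the fibre over $p_f$ and is the identity when $p_f=n_f$. The {\it vertex chart} is
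\begin{equation}
(X,z)\mapsto e^{i\eps(z+\tau_f)}A_f\exp_{q_f}(\eps X),\qquad (X,z)\in\R^2\times\T .
\label{vertex}
\end{equation}
On compact sets the metric in this chart is Euclidean up to $O(\eps)$.

For each side $e$ of $f$ there is also an {\it edge chart}. After a unitary change of coordinates in $\C^2$ it is
$$(t,y,z)\mapsto\big(\cos(\tfrac\pi4-\eps y)\,e^{i\eps(z+t)},\ \sin(\tfrac\pi4-\eps y)\,e^{i\eps(z-t)}\big).$$
We arrange that its origin is that of (\ref{vertex}), and that $\{y=0,\ 0\le t\le L_e\}$ lies over $\gamma_e(p)$, where $L_e=m\theta_e(p)/2$. The metric is
$$dt^2+dy^2+dz^2+2\sin(2\eps y)\,dt\,dz .$$
The chart which starts from the other face $f'$ has coordinates $t'=L_e-t$, $y'=-y$ and $z'=z+{\rm const}$.

Choose the sign of the coordinate $y$ in Proposition \ref{tower} to match. Then on compact sets the edge and vertex charts differ by $O(\delta+\eps)$ in every $C^k$ norm. Fix $R$ so large that the three groups of wings are well separated for $t\ge R$, and that the $\eta_i$ are small there compared with the gaps between the $y_i$. Call the complement of the wings $\{t>R\}$ the {\it core} of $\cT_f$. Using a cut-off function of $t$, we form a chart on a neighbourhood of $\cT_f\cap\{t\le R+2\}$ which is the vertex chart near the core and the edge chart for $t\ge R+1$. We place this part of the tower in $M$ by this chart.

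Along the edge $e$ there arrive $\ell_e$ wings from each end. We pair them in order of increasing $y$. Suppose that a pair is given by $y=y_i+\eta_i(t,z)$ and $y'=y_j'+\eta_j'(t',z')$. Since $2\eps L_e=\theta_e(p)$ stays in a compact subset of $(0,\pi)$, the problem
$$\omega''+4\eps^2\omega=0,\qquad \omega(0)=y_i,\quad\omega(L_e)=-y_j'$$
has a unique solution, with $\omega=O(1)$ and $\omega'=O(\eps)$. Alter $\omega$ by $O(\eps)$, within distance $R+3$ of each end, so that it equals its end value within distance $R+2$. Join the two wings by the {\it strip}
$$y=w_0=\omega(t)+\zeta(t)\eta_i(t,z)-\zeta(t')\eta_j'(t',z'),$$
where the cut-off $\zeta$ is $1$ for $t\le L_e/4$ and $0$ for $t\ge L_e/3$.

This defines a closed surface $\Sigma_0\subset M$. The difference of two of the unaltered functions $\omega$ over the same edge is positive and concave, so it is at least the smaller of its end values. Thus different strips are a definite distance apart, and $\Sigma_0$ is embedded.

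\subsection{The equation}

On each tower fix a transverse line field, spanned by $\partial/\partial y$ on the wings, and a smooth measure, equal to $dt\,dz$ on the wings. Both extend over the strips. We deform $\Sigma_0$ by adding, in the charts, a small section $u$ of this line field. We treat $u$ as a function by choosing a local unit generator $\xi$. On a strip the deformed surface is the graph of $w=w_0+u$. Define $\cE(u)$ by writing the first variation of area as $\int\cE(u)\,\dot u$. Then the surface is minimal where $\cE(u)=0$.

On a strip the area element is
$$\big(\cos^2(2\eps w)+|\nabla w|^2-2\sin(2\eps w)\,w_tw_z\big)^{1/2}.$$
This depends only on $Y=(\eps w,\nabla w)$ and equals $1-2\eps^2w^2+\frac12|\nabla w|^2+O(|Y|^3)$. Hence
\begin{equation}
\cE=-a^{ij}(Y)\,w_{ij}+\eps\,b(Y),\qquad a^{ij}(0)=\delta^{ij},\quad b(Y)=-4\eps w+O(|Y|^2),
\label{strip}
\end{equation}
where $a^{ij}$ and $b$ are smooth functions of $Y$ independent of $\eps$.

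Let $d$ be $\min(t,t')$ on the wings and strips and $R$ on the cores, and put $\sigma=e^{-d/2}$. Fix $\alpha\in(0,1)$, write $|\cdot|_\alpha$ for the $C^{0,\alpha}$ norm on the unit ball about a point, and set
$$\|G\|_0=\sup\frac{|G|_\alpha}{\sigma+\eps^2},\qquad
\|u\|_2=\sup\left(|u|+\frac{|\nabla u|}{\sigma+\eps}+\frac{|\nabla^2u|_\alpha}{\sigma+\eps^2}\right).$$
We need three estimates, in the last of which $u$ is small:
\begin{equation}
\|\cE(0)\|_0\le C(\delta+\eps),
\label{error}
\end{equation}
\begin{equation}
|D\cE(0)u+\Delta u+4\eps^2u|_\alpha\le C(e^{-d}+\eps)(\sigma+\eps^2)\|u\|_2\quad\hbox{on the strips},
\label{lin}
\end{equation}
\begin{equation}
\|D^2\cE(u)(u_1,u_2)\|_0\le C\|u_1\|_2\|u_2\|_2 .
\label{quad}
\end{equation}
Where $d$ is bounded, $\Sigma_0$ and the metric are within $O(\delta+\eps)$ of a tower in flat space, and the estimates are immediate. Elsewhere we use (\ref{strip}), together with the bounds $Y=O(e^{-d}+\eps)$ and $\nabla^2w_0=O(e^{-d}+\eps^2)$ at $w=w_0$. The wings are minimal in flat space, so $a^{kl}(0,\nabla\eta_i)\,\partial_k\partial_l\eta_i=0$. It follows that for $d\ge R+3$
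$$\cE(0)=-(\omega''+4\eps^2\omega)+O(\eps e^{-d}+\eps^3)=O(\eps e^{-d}+\eps^3),$$
apart from an error $O(e^{-d})$ where $\zeta$ is not constant. There $d\ge L_e/4$, so (\ref{error}) holds. For the other two, differentiate (\ref{strip}) and note that a variation $u$ changes $Y$ by at most $C(\sigma+\eps)\|u\|_2$. The terms in (\ref{lin}) are bounded by $\|u\|_2$ times
$$(e^{-d}+\eps)(\sigma+\eps^2),\qquad(\sigma+\eps)(e^{-d}+\eps^2),\qquad\eps(e^{-d}+\eps)(\sigma+\eps).$$
Those in (\ref{quad}) are bounded by $\|u_1\|_2\|u_2\|_2$ times $(\sigma+\eps)(\sigma+\eps^2)$ or $\eps(\sigma+\eps)^2$. Each is of the size claimed.

On the tower in flat space, the linearization of $\cE$ is a formally self-adjoint operator $\mathcal{J}_f$, and $\mathcal{J}_fu=0$ if and only if $u\langle\xi,\nu\rangle$ is a Jacobi field. By Proposition \ref{kernel} its bounded kernel is spanned by
$$\varphi_{f,a}=\nu_a/\langle\xi,\nu\rangle,\qquad a=1,2,3 .$$
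Let $\psi_{f,a}$ be the product of $\varphi_{f,a}$ with a non-negative cut-off function, independent of $a$, not identically zero, and supported inside the core. The $\nu_a$ are linearly independent on any open set, so the matrix $\int\psi_{f,a}\varphi_{f,b}$ is positive definite. For $\lambda=(\lambda_{f,a})$ write $\lambda\psi=\sum\lambda_{f,a}\psi_{f,a}$.

\begin{prp}\label{linear}
If $\delta$ and $\eps$ are small, then for every $G\in C^{0,\alpha}(\Sigma_0)$ there is a unique pair $(u,\lambda)$ with
$$D\cE(0)u=G+\lambda\psi,\qquad\int u\,\psi_{f,a}=0\quad\hbox{for all }f,a,$$
and it satisfies $\|u\|_2+|\lambda|\le C\|G\|_0$.
\end{prp}
\begin{prf}
The problem is Fredholm of index zero, so it is enough to prove the estimate.

Consider first $\Delta u+4\eps^2u=G$ on a strip, and suppose that $\|G\|_0$ and the $C^{2,\alpha}$ norm of $u$ on $\{d\le R+3\}$ are at most $1$. Let $\bar u(t)$ be the mean of $u$ over $z$. Because $2\eps L_e$ stays away from $0$ and $\pi$, the Dirichlet Green's function of $\partial_t^2+4\eps^2$ with pole at $s$ is bounded by $Cd(s)$. As $\int d(s)\,(\sigma+\eps^2)\,ds\le C$, we get $|\bar u|\le C$. The equation then gives $|\bar u''|_\alpha\le C(\sigma+\eps^2)$. Also $\bar u'=O(\eps)$ at some point in the middle third of the interval, so integration gives $|\bar u'|\le C(\sigma+\eps)$.

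The $L^2$ norm $n(t)$ of $u-\bar u$ over a circle satisfies
$$n''\ge(1-4\eps^2)\,n-C(\sigma+\eps^2)$$
wherever it is positive. Comparison with a multiple of $e^{-t/2}+e^{-t'/2}+\eps^2$ shows that $n\le C(\sigma+\eps^2)$. By the Schauder estimates the same bound holds for the local $C^{2,\alpha}$ norms of $u-\bar u$. Thus $\|u\|_2\le C$ on the strip.

Now let $(u,\lambda)$ solve the problem in the statement. By (\ref{lin}), the difference between $D\cE(0)$ and $-\Delta-4\eps^2$ has small norm on $\{d\ge R_1\}$ for a fixed large $R_1$, and can be absorbed. Using interior estimates on the remaining part, we obtain
\begin{equation}
\|u\|_2\le C\Big(\|G\|_0+|\lambda|+\sup_{d\le R_1+2}|u|\Big).
\label{local}
\end{equation}

If the proposition were false, there would be a sequence with $\delta,\eps\to0$, $\|G\|_0\to0$ and $\|u\|_2+|\lambda|=1$. A subsequence converges on compact subsets of each tower $\cT_f$. The limit $u$ is bounded, has exponentially decaying gradient, and satisfies $\mathcal{J}_fu=\sum_a\lambda_{f,a}\psi_{f,a}$. Multiply by $\varphi_{f,b}$ and integrate by parts. The boundary terms vanish at infinity, so $\sum_a\lambda_{f,a}\int\psi_{f,a}\varphi_{f,b}=0$ and $\lambda=0$. Then $u$ is a combination of the $\varphi_{f,a}$ which is orthogonal to the $\psi_{f,a}$, so $u=0$. This contradicts (\ref{local}).
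\end{prf}

\begin{prp}\label{solve}
If $\delta$ and $\eps$ are small, there is a solution of
\begin{equation}
\cE(u)=\lambda\psi,\qquad\int u\,\psi_{f,a}=0\quad\hbox{for all }f,a,
\label{reduced}
\end{equation}
with $\|u\|_2+|\lambda|\le C(\delta+\eps)$. The resulting surface $\Sigma(p,\tau)$ is smooth and embedded, and depends smoothly on $(p,\tau)$.
\end{prp}
\begin{prf}
By (\ref{error}), (\ref{quad}) and Proposition \ref{linear}, the contraction mapping principle gives a solution with this bound, unique in a ball of fixed radius. For fixed $m$, identify the surfaces $\Sigma_0$ for nearby parameters by a smooth family of diffeomorphisms which is the identity on the cores. The implicit function theorem and uniqueness then give smooth dependence. The surface is smooth by elliptic regularity. It is embedded because $u$ is small in $C^2$ and the strips are a definite distance apart.
\end{prf}

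\section{The minimal surface of a polyhedron}

We now choose $p$ and $\tau$ so that $\lambda$ vanishes. The towers interact with each other's phases far too weakly for us to compute the right $\tau$. Instead we use the fact that the phases range over a compact manifold.

\begin{thm}\label{poly}
Let $P$ be an admissible polyhedron. For every sufficiently large $m$ there is a closed connected embedded minimal surface $\Sigma_m\subset S^3$, invariant under $\Z_m$, of genus $1+m\big(\sum_e\ell_e-|\cF|\big)$. As $m\to\infty$,
\begin{itemize}
\item $\Sigma_m$ converges as a varifold to the sum of the annuli $h^{-1}(\gamma_e)$, taken with multiplicities $\ell_e$;
\item one of the components $\Omega_m$ of $S^3\setminus\Sigma_m$ converges in measure to the union of the sets $h^{-1}(C_x)$ over the black vertices $x$.
\end{itemize}
In particular
$$\operatorname{Area}(\Sigma_m)\to\pi\sum_e\ell_e\theta_e,\qquad\Gamma(\Sigma_m)\to\frac12\sum_{x\ {\rm black}}K(x).$$
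\end{thm}
\begin{prf}
Let $\cA(p,\tau)$ be the area of $\Sigma(p,\tau)$ in $M$. The mean curvature vector $\vec H$ of this surface is supported in the cores. For a vector field $Z$ put
$$W_f(Z)=-\int_{{\rm core\ of\ }f}\langle\vec H,Z\rangle .$$
A variation of $(p,\tau)$ moves the vertex chart (\ref{vertex}) by a Killing field $Z_f$ of $M$. So the core moves with velocity $Z_f+\dot u\,\xi$. Differentiating the constraint in (\ref{reduced}) gives $\int\dot u\,\psi_{f,a}=0$, so the second term does not change the area to first order. Hence
\begin{equation}
\dot\cA=\sum_fW_f(Z_f).
\label{dA}
\end{equation}

Cut off the wings around $f$ at $t=\eps^{-1/2}$. The tangential divergence of a Killing field vanishes, so $W_f(Z_f)$ is minus the flux of $Z_f$ through the boundary circles. On these circles $\nabla w\to0$ as $\eps\to0$, so each has length $2\pi+o(1)$ and conormal $\partial/\partial t+o(1)$. For a unit variation $\dot p$, the field $(2/m)Z_f$ is bounded, has covariant derivative $O(\eps)$, and has horizontal part $\dot p_f$ at the origin of the chart. There are $\ell_e$ circles in the direction $v_{f,e}(p)$. Comparing with (\ref{length}), we find that
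\begin{equation}
\frac1{\pi m}\,\nabla_p\cA=\nabla\Lambda+o(1)\quad\hbox{as }m\to\infty,
\label{grad}
\end{equation}
uniformly in $(p,\tau)$.

Take a submanifold of $(S^2)^{\cF}$ through $p^0$ which is complementary to the orbit of $SO(3)$. By Proposition \ref{net} and the Morse lemma, it has coordinates $(s_-,s_+)\in\R^a\times\R^b$ in which
$$\Lambda=\Lambda(p^0)-|s_-|^2+|s_+|^2 .$$
For small $r$ consider the compact set $\mathcal{B}=\{|s_-|\le r,\ |s_+|\le r\}\times\T^{\cF}$, with the product metric. By (\ref{grad}), for large $m$ the downward gradient of $\cA$ points strictly out of $\mathcal{B}$ along $\mathcal{B}_-=\{|s_-|=r\}$ and strictly inwards along $\{|s_+|=r\}$.

Suppose $\cA$ had no critical point in $\mathcal{B}$. Then every trajectory would reach $\mathcal{B}_-$ in a finite time, depending continuously on the starting point. So $\mathcal{B}$ would deformation retract onto $\mathcal{B}_-$. This is impossible because $H_a(\mathcal{B},\mathcal{B}_-)\ne0$. Hence there is a critical point. Letting $r$ tend to zero slowly with $\eps$, we obtain critical points for all large $m$ with $p\to p^0$. Proposition \ref{solve} then gives $\|u\|_2\to0$.

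We claim that $\lambda=0$ at these points. By (\ref{dA}), $\sum_fW_f(Z_f)=0$ when $(Z_f)$ comes from a variation of $s_-$, $s_+$ or $\tau$. The same is true when all the $Z_f$ are equal to a single Killing field generated by $SU(2)$, since the surface is closed. Take bases for these three kinds of variation, and multiply by $2/m$ except for the variations of $\tau$. We get $3|\cF|$ linear equations for $\lambda$.

As $m\to\infty$, each $Z_f$ converges on the core to a constant vector $k_f\in\R^3$. The tuples $(k_f)$ so obtained form a basis of $(\R^3)^{\cF}$. Indeed the phases give the vertical directions, while the submanifold and the orbit of $SO(3)$ give all the horizontal ones. Since $u\to0$, (\ref{reduced}) gives
$$W_f(Z_f)=\sum_a\lambda_{f,a}\Big(\sum_bk_{f,b}\int\psi_{f,a}\varphi_{f,b}+o(1)\Big).$$
The matrix of our equations therefore tends to an invertible one, and $\lambda=0$ for large $m$.

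So $\Sigma(p,\tau)$ is an embedded minimal surface in $M$. Let $\Sigma_m$ be its preimage in $S^3$. This is connected, because any two closed minimal surfaces in $S^3$ meet \cite{Fra}. Each tower contributes $2$ minus the perimeter of its face to the Euler characteristic of $\Sigma(p,\tau)$, and the strips contribute nothing. Hence $\chi(\Sigma_m)=2m(|\cF|-\sum\ell_e)$, which gives the genus.

Now return to the round metric. The surface lies within $O(\eps)$ of the preimage of the net $\bigcup\gamma_e(p)$, and $p\to p^0$. The part where $d\le\eps^{-1/2}$ has area $O(\eps^{1/2})$. The rest consists of $\ell_e$ graphs over each annulus, with slopes tending to zero. This proves varifold convergence.

Each compact subset of the interior of $h^{-1}(C_x)$ eventually lies on one side of $\Sigma_m$. A short path across $h^{-1}(\gamma_e)$ meets $\Sigma_m$ transversely $\ell_e$ times. So two adjacent cells lie on the same side exactly when $\ell_e$ is even, that is, when their vertices have the same colour. This proves the second assertion. Finally, $h^{-1}(\gamma_e)$ has area $\pi\theta_e$, and $h^{-1}(C_x)$ is the fraction $K(x)/4\pi$ of $S^3$ by volume.
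\end{prf}

\section{The enclosed region}

To state the main theorem in full, recall the {\it first area measure} $S_1(B)$ of a convex body $B\subset\R^3$ \cite[Chapter 4]{Sch}. It is a measure on $S^2$, homogeneous of degree one in $B$ and weakly continuous under Hausdorff convergence. For a polyhedron it is half the sum of the arclength measures on the arcs $\gamma_e$, with weights $\ell_e$. Let $\mu_B$ be the Hopf-invariant probability measure on $S^3$ which projects to a multiple of $S_1(B)$. By Theorem \ref{poly}, the normalized area measure of $\Sigma_m$ tends to $\mu_P$.

\begin{thm}\label{main}
Let $\rho:S^2\to[0,1]$ be measurable and let $B\subset\R^3$ be a convex body with interior points. There are closed connected embedded minimal surfaces $\Sigma_j=\partial\Omega_j$ in $S^3$ such that, for every continuous function $\phi$,
$$\int_{\Omega_j}\phi\to\int_{S^3}\phi\,(\rho\circ h),\qquad
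\frac1{\operatorname{Area}(\Sigma_j)}\int_{\Sigma_j}\phi\to\int_{S^3}\phi\,d\mu_B .$$
If $\rho$ is the characteristic function of a set $E$, then $\Omega_j\to h^{-1}(E)$ in measure. The Wess-Zumino terms of closed embedded minimal surfaces in $S^3$ are dense in $\R/2\pi\Z$.
\end{thm}
\begin{prf}
By approximation and a diagonal argument we may suppose that $\partial B$ is smooth, with positive curvature. Choose a dense sequence of points in $\partial B$, no four coplanar, and let $P_j$ be the convex hull of the first $j$. These are polyhedra converging to $B$. The largest diameter of a cell $C_x$ of $P_j$ tends to zero. For otherwise two distinct supporting planes would, in the limit, pass through one point of the smooth surface $\partial B$.

Divide $S^2$ into finitely many small triangles. In each triangle $D$, colour black enough of the cells contained in $D$ for their total area to tend to $\int_D\rho$, and colour all other cells white. If the triangulation is refined slowly as $j\to\infty$, the characteristic function of the black set tends weakly to $\rho$.

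By Proposition \ref{round}, a large multiple of $P_j$ can be replaced by an admissible polyhedron with this colouring, changing the cells and the measure $\mu_{P_j}$ as little as we please. Apply Theorem \ref{poly} to it, with $m$ large enough. This gives the two limits.

The characteristic functions of the $\Omega_j$ are bounded, so the first limit holds for all integrable $\phi$. When $\rho$ is the characteristic function of $E$, apply it to the characteristic functions of $h^{-1}(E)$ and of its complement to get convergence in measure. Finally, $\Gamma(\Sigma_j)$ tends to $\frac12\int_{S^2}\rho$, which can be any number in $[0,2\pi]$.
\end{prf}

\begin{rmk}
If $\Omega_j$ is invariant under $\Z_{m_j}$ and $m_j\to\infty$, then any weak limit of the characteristic functions has the form $\rho\circ h$ with $0\le\rho\le1$. The theorem says that, for such sequences, minimality of the boundary imposes no further condition on the limit.
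\end{rmk}

\section{Examples}

\subsection{The regular tetrahedron}
The regular tetrahedron with edges of length $2$ is admissible, and all its vertices have the same colour. We obtain embedded minimal surfaces of genus $8m+1$. They converge with multiplicity two to six flat annuli, which meet in threes at $120^\circ$ along four great circles. One side of $\Sigma_m$ is squeezed between the pairs of sheets, so $\Gamma\to0$ modulo $2\pi$.

\subsection{Pyramids}
Take a pyramid whose base is equilateral with even side $b$, and whose three other edges have odd length $a$, where $b<\sqrt3\,a$. It is admissible, and we may take the apex to be the only black vertex. The surfaces have genus $1+m(3a+3b-4)$ and
$$\lim_{m\to\infty}\Gamma(\Sigma_m)=\pi-3\arcsin\frac b{2a}.$$
For $a=3$ and $b=2$ the enclosed region fills about $33.8\%$ of the sphere. The ratios $b/a$ are dense in $(0,\sqrt3)$, so these limits are dense in $(0,\pi)$, and the complementary regions account for $(\pi,2\pi)$. Thus pyramids already give the last assertion of Theorem \ref{main}.

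\vskip .25cm
Two questions remain open. We have proved that the values of $\Gamma$ are dense, but we have not decided whether any given value is attained. And our limiting regions are unions of Hopf circles. It is natural to ask whether {\it every} measurable subset of $S^3$ is a limit of regions with minimal boundary. A polytope in $\R^4$ provides a candidate for the limiting surface, but one would need a new local model at the points where several saddle towers meet.

\begin{thebibliography}{99}
\bibitem{Alm} F.~J.~Almgren, Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, {\it Ann. of Math.} {\bf 84} (1966), 277--292.
\bibitem{Bre} S.~Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, {\it Acta Math.} {\bf 211} (2013), 177--190.
\bibitem{CT} H.~Chen and M.~Traizet, Gluing Karcher-Scherk saddle towers I: Triply periodic minimal surfaces, {\it J. reine angew. Math.} {\bf 808} (2024).
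\bibitem{CS} J.~Choe and M.~Soret, New minimal surfaces in $S^3$ desingularizing the Clifford tori, arXiv:1304.3184.
\bibitem{CR} C.~Cos\'{\i}n and A.~Ros, A Plateau problem at infinity for properly immersed minimal surfaces with finite total curvature, {\it Indiana Univ. Math. J.} {\bf 50} (2001), 847--879.
\bibitem{Dehn} M.~Dehn, \"Uber die Starrheit konvexer Polyeder, {\it Math. Ann.} {\bf 77} (1916), 466--473.
\bibitem{Fra} T.~Frankel, On the fundamental group of a compact minimal submanifold, {\it Ann. of Math.} {\bf 83} (1966), 68--73.
\bibitem{HHT} L.~Heller, S.~Heller and M.~Traizet, The enclosed volume for periodic constant mean curvature surfaces, arXiv:2601.14935.
\bibitem{Hit} N.~J.~Hitchin, The Wess-Zumino term for a harmonic map, {\it J. reine angew. Math.} {\bf 543} (2002), 83--101.
\bibitem{JS} H.~Jenkins and J.~Serrin, Variational problems of minimal surface type II, {\it Arch. Rational Mech. Anal.} {\bf 21} (1966), 321--342.
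\bibitem{Kap1} N.~Kapouleas, Doubling and desingularization constructions for minimal surfaces, arXiv:1012.5788.
\bibitem{Kap2} N.~Kapouleas, Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I, {\it J. Differential Geom.} {\bf 106} (2017), 393--449.
\bibitem{KW} N.~Kapouleas and D.~Wiygul, Minimal surfaces in the 3-sphere by desingularizing intersecting Clifford tori, arXiv:1701.05658.
\bibitem{KY} N.~Kapouleas and S.-D.~Yang, Minimal surfaces in the three-sphere by doubling the Clifford torus, {\it Amer. J. Math.} {\bf 132} (2010), 257--295.
\bibitem{Kar} H.~Karcher, Embedded minimal surfaces derived from Scherk's examples, {\it Manuscripta Math.} {\bf 62} (1988), 83--114.
\bibitem{KPS} H.~Karcher, U.~Pinkall and I.~Sterling, New minimal surfaces in $S^3$, {\it J. Differential Geom.} {\bf 28} (1988), 169--185.
\bibitem{Ket} D.~Ketover, Flipping Heegaard splittings and minimal surfaces, arXiv:2211.03745.
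\bibitem{PT} J.~P\'erez and M.~Traizet, The classification of singly periodic minimal surfaces with genus zero and Scherk-type ends, {\it Trans. Amer. Math. Soc.} {\bf 359} (2007), 965--990.
\bibitem{Sch} R.~Schneider, {\it Convex bodies: the Brunn-Minkowski theory}, second edition, Cambridge University Press, 2014.
\bibitem{Tra} M.~Traizet, Construction de surfaces minimales en recollant des surfaces de Scherk, {\it Ann. Inst. Fourier} {\bf 46} (1996), 1385--1442.
\bibitem{Wiy} D.~Wiygul, Minimal surfaces in the 3-sphere by stacking Clifford tori, arXiv:1502.07420.
\end{thebibliography}

\end{document}
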